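\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumptionSD}{Assumption SD}
\newtheorem*{algorithmA}{Algorithm A}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}

\title{Interior points of homogeneous self-affine sets for almost every matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We investigate the set of states that a stable linear system in $\R^d$ attains with $q$ control values. This is a homogeneous self-affine set, and it has measure zero if the system matrix satisfies $q\,|\det M|<1$. For every dimension and every fixed set of control values, we prove that it has interior points for almost every $M$ with $q\,|\det M|>1$. In fact, the natural self-affine measure has a H\"older continuous density. No transversality condition is assumed.
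\end{abstract}

\noindent\textbf{AMS Subject Classification:} 28A80, 11A63, 93B03

\section{Introduction}

This article deals with representation problems of the type
\begin{equation}\label{eq:P}\tag{\textbf{P}}
\text{find } w_0,w_1,\ldots\in\D\quad\text{with}\quad \sum_{j=0}^\infty M^jw_j=z .
\end{equation}
The data are a set $\D\subset\R^d$ with $q\ge2$ elements, a real $d\times d$ matrix $M$ of spectral radius less than one, and a target $z\in\R^d$. We write $\K$ for the set of targets for which \eqref{eq:P} is solvable.

From the point of view of control, $\D$ is the set of admissible inputs, and $q=2$ corresponds to bang-bang controls. For invertible $M$, the set $\K$ consists of the initial states from which the unstable system $x_{j+1}=M^{-1}(x_j-w_j)$ can be kept bounded. From the point of view of fractal geometry, $\K$ is the attractor of the maps $x\mapsto Mx+a$, $a\in\D$. It carries the distribution $\mu$ of the series in \eqref{eq:P} with independent, uniformly distributed digits. In both settings one wants to know whether $\K$ has interior points. A comparison of volumes shows that $q\,|\det M|\ge1$ is necessary. The question is whether this condition is also sufficient for typical matrices. We refer to \cite{PS00} for problems on interior points in parameter families, and to \cite{Sh06,HS15,HS17} for the self-affine family with two digits.

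One approach is to construct the digits directly. For two digits and planar diagonal matrices close to the identity this was done in \cite{Gu08,DJK14,HS17}. Hare and Sidorov \cite{HS15} proved that $\K$ has interior points if $\D=\{\pm a\}$, the vector $a$ is cyclic for $M$, and $|\det M|\ge2^{-1/d}$. The gap between this bound and the necessary bound $1/2$ widens with the dimension.

A second approach is the transversality method of Pollicott and Simon \cite{PoSi95} and Solomyak \cite{So95}, in which one averages over parameters. Shmerkin \cite{Sh06} applied it to planar diagonal matrices and obtained positive measure and interior points in parts of the parameter region. If the digits are varied instead of the matrix and $\|M\|<1/2$, then $q\,|\det M|>1$ typically gives positive measure \cite{JPS07}, whereas the criterion of Feng and Feng \cite{FF23} for interior points requires $q\,|\det M|^2>1$. The method has two limitations. It is obstructed by power series with multiple zeros, see \cite{SS06}. Moreover, it yields $L^2$ estimates, and passing to continuity by writing $\mu$ as a convolution of two factors squares the determinant.

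The first limitation can be overcome by inverse theorems from additive combinatorics \cite{Ho14,Sh14,Sh19}. These give absolute continuity for typical real and complex Bernoulli convolutions \cite{Sh14,SS16}, and the dimension of $\mu$ for diagonal matrices \cite{RR24}. Power Fourier decay for typical diagonal matrices is proved in \cite{So22}, and recent results on $L^p$ densities of self-similar measures can be found in \cite{KK26}. None of these results provides interior points of self-affine sets down to the volume threshold.

We prove that for every $d$ and every $\D$, the measure $\mu$ has a H\"older continuous density for Lebesgue almost every $M$ with $q\,|\det M|>1$. Our main interest is the non-conformal case, in which the eigenvalues have different moduli.

The proof is self-contained. As in the Erd\H{o}s--Kahane argument \cite{Er40}, the eigenvalues are revealed with increasing precision. We apply transversality to each new range of precision separately. If too many digit sequences have nearly the same sum, then many of their subwords share this property, and each range of precision removes an exponential proportion of such words. After sufficiently many ranges no word is left. Multiple zeros are treated by applying the same argument to derivatives.

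Section~\ref{sec2} introduces the coordinates and the counting functions. The refinement of the eigenvalues is carried out in Section~\ref{sec3}. In Section~\ref{sec4} we show that a fixed point iteration for the density converges uniformly. This leads to our main result, Theorem~\ref{thm:main} in Section~\ref{sec43}.

\paragraph*{Notation.}
We set $h:=\log q$. The letter $C$ stands for constants that do not depend on the length of any word. In asymptotic arguments, $n$ tends to infinity, possibly along a subsequence, while the matrix is fixed and all lengths are $O(n)$. We write $A\lesssim B$ if $A\le e^{o(n)}B$.

\section{Problem setting and preliminary results}\label{sec2}

For a word $w=(w_0,\dots,w_{n-1})\in\D^n$ we put $X(w):=\sum_{j<n}M^jw_j$. Throughout, $M$ is invertible.

\subsection{A necessary condition and the density iteration}

The set $\K$ is compact, it is the support of $\mu$, and $\K=\bigcup_{a\in\D}(M\K+a)$. Taking Lebesgue measure on both sides gives the following well-known fact.

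\begin{lemma}\label{lem:necessary}
If $q\,|\det M|<1$, then $\K$ has Lebesgue measure zero.
\end{lemma}

A density of $\mu$ is a fixed point of the operator
\[
(\cL f)(x):=\frac1{q\,|\det M|}\sum_{a\in\D}f\big(M^{-1}(x-a)\big).
\]
We construct it by successive approximation.

\begin{algorithmA}
Choose a probability density $f_0\in C_c^\infty(\R^d)$, and set $f_{n+1}:=\cL f_n$ for $n\ge0$.
\end{algorithmA}

The function $f_n$ is the density of $X(w)+M^nY$, where $w$ is uniform on $\D^n$ and $Y$ is independent of $w$ with density $f_0$. Hence the iterates are supported in a common ball and converge weakly to $\mu$.

\subsection{Eigenvalue coordinates}

Most of the analysis takes place in a fixed system of eigenspaces.

\begin{assumptionSD}[Separated digits]
The space $\R^d$ is identified with a product $\F_1\times\dots\times\F_r$, where $\F_l\in\{\R,\mathbb C\}$, and each coordinate map $a\mapsto a_l$ is injective on $\D$.
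\end{assumptionSD}

Let $\Lambda$ be the set of all $\lambda\in\F_1\times\dots\times\F_r$ with $0<|\lambda_l|<1$ for every $l$. We denote by $M_\lambda$ the coordinatewise multiplication by $\lambda$, and define
\[
\chi_l:=(\dim_\R\F_l)\log\frac1{|\lambda_l|},\qquad \chi:=\sum_{l=1}^r\chi_l=-\log|\det M_\lambda| .
\]
The condition $q\,|\det M_\lambda|>1$ then reads $\chi<h$.

\begin{lemma}\label{lem:reduction}
Let $\mathcal B$ be a Borel set of matrices of spectral radius less than one. Suppose that $\{\lambda\in\Lambda: M_\lambda\in\mathcal B\}$ is a null set for every linear identification satisfying Assumption SD. Then $\mathcal B$ is a null set.
\end{lemma}

\begin{proof}
Outside the zero set of a nontrivial polynomial, $M$ is invertible, its eigenvalues are simple, and every difference of two distinct digits is a cyclic vector. Such a matrix has the form $S^{-1}M_\lambda S$ with a linear isomorphism $S:\R^d\to\F_1\times\dots\times\F_r$. A cyclic vector has no vanishing coordinate, so Assumption SD holds for $S$ and for all nearby isomorphisms.

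The map $(S,\lambda)\mapsto S^{-1}M_\lambda S$ is a submersion at this point. Indeed, the range of its derivative contains all commutators with $M$ and the centralizer of $M$, and these two spaces are complementary. By Fubini's theorem, the preimage of $\mathcal B$ is null near $(S,\lambda)$. Therefore $\mathcal B$ is null near $M$.
\end{proof}

From now on, up to and including Theorem~\ref{thm:uniform}, Assumption SD is in force and $M=M_\lambda$.

\subsection{Counting functions}

For $v,w\in\D^n$ we introduce the polynomials
\[
P^{vw}_l(\zeta):=\sum_{j<n}(v_j-w_j)_l\,\zeta^j ,
\]
so that $X(v)-X(w)=(P_l^{vw}(\lambda_l))_l$. Their coefficients lie in a finite set. Consequently, their derivatives of any fixed order are bounded on compact subsets of the unit disc, uniformly in $v$, $w$ and $n$.

For $\sigma\in\N_0^r$, let $N_n(\sigma)$ be the largest cardinality of a set $F\subset\D^n$ with
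\begin{equation}\label{eq:jets}
|(P_l^{vw})^{(s)}(\lambda_l)|\le|\lambda_l|^n\qquad\text{for all } v,w\in F,\ 1\le l\le r,\ 0\le s<\sigma_l .
\end{equation}
We write $e_l$ for the unit multi-indices and $\one:=(1,\dots,1)$. The next lemma allows us to count words piece by piece.

\begin{lemma}\label{lem:split}
Let $0\le i\le j\le n$ and $R\ge1$. Suppose that the words in $F\subset\D^n$ have a common prefix of length $i$ and satisfy \eqref{eq:jets} with right-hand side $R|\lambda_l|^j$. Then the subwords $(w_i,\dots,w_{j-1})$, $w\in F$, satisfy \eqref{eq:jets} with right-hand side $C(1+j)^CR|\lambda_l|^{j-i}$, and their number is at most
\[
C\big((1+j)R\big)^C N_{j-i}(\sigma).
\]
If $j=n$, then $1+j$ may be replaced by $1+i$. The constants are locally uniform in $\lambda$.
\end{lemma}

\begin{proof}
We have $\zeta^{-i}P_l^{vw}=f+\zeta^{j-i}\tilde f$, where $f$ belongs to the subwords and $\tilde f$ belongs to the remaining letters. If $j=n$, then $\tilde f=0$. The first claim follows from the Leibniz rule. For the second, we cover the possible values of the derivatives by sets of diameter $|\lambda_l|^{j-i}$.
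\end{proof}

\begin{lemma}\label{lem:alpha}
The limit $\alpha(\sigma):=\lim_{n\to\infty}n^{-1}\log N_n(\sigma)$ exists for every $\lambda\in\Lambda$. It is nonincreasing in $\sigma$, equals $h$ for $\sigma=0$, and vanishes if some $\sigma_l$ is large enough. For each $\delta>0$ there are $C>0$ and a neighborhood of $\lambda$ on which $N_n(\sigma)\le Ce^{(\alpha(\sigma)+\delta)n}$ for all $n$, with $\alpha(\sigma)$ evaluated at $\lambda$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:split} gives $N_n\le C(1+m)^CN_mN_{n-m}$ for $m\le n$. Iterating this with fixed $m$, we find
\[
\limsup_{n\to\infty} n^{-1}\log N_n\le m^{-1}\log\big(C(1+m)^CN_m\big),
\]
so the limit exists. For fixed $m$, a set satisfying \eqref{eq:jets} at a point close enough to $\lambda$ satisfies it at $\lambda$ up to a factor two. Hence $N_m$ increases at most by a constant factor near $\lambda$, and the same iteration proves the last claim. Monotonicity and $\alpha(0)=h$ are clear.

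The power series with coefficients in $\{(a-a')_l:a,a'\in\D\}$ and nonzero constant term form a compact set, and none of them vanishes identically. Thus there are $s_0$ and $c_0>0$ such that each of them satisfies $\max_{s<s_0}|f^{(s)}(\lambda_l)|\ge c_0$. Let $\sigma_l\ge s_0$, and let two words in a set satisfying \eqref{eq:jets} first differ at position $i$. Assumption SD and Lemma~\ref{lem:split} give $c_0\le Cn^C|\lambda_l|^{n-i}$. Hence all words in the set agree except in their last $O(\log n)$ letters, and $\alpha(\sigma)=0$.
\end{proof}

\section{Successive refinement of the eigenvalues}\label{sec3}

We first specify what it means to know $\lambda$ with precision $y\in\N$. Let $Q_y(\lambda_l)$ be the largest half-open dyadic cube $Q\subset\F_l$ that contains $\lambda_l$ and has side length at most $\inf_{\zeta\in Q}|\zeta|^y$. For each $y$, two such cubes are equal or disjoint, and the cubes are nested as $y$ grows. For large $y$ the side length lies between $|\lambda_l|^y/4$ and $|\lambda_l|^y$. A function of $\lambda$ is said to have \emph{level} $y$ if it depends only on $Q_y(\lambda_1),\dots,Q_y(\lambda_r)$.

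Let $f$ be a derivative of bounded order of some $P_l^{vw}$. We call $f$ \emph{$y$-small} if its modulus at the center of $Q_y(\lambda_l)$ is at most $e^{\sqrt y}$ times the side length. This property has level $y$. Since $f'$ is bounded, we have for fixed $C$ and large $y$
\begin{equation}\label{eq:small}
|f(\lambda_l)|\le y^C|\lambda_l|^y\ \Longrightarrow\ f\text{ is $y$-small}\ \Longrightarrow\ |f(\lambda_l)|\le2e^{\sqrt y}|\lambda_l|^y .
\end{equation}

\subsection{Transversality on small cubes}

Fix a set $L\subset\{1,\dots,r\}$ and $t\in\N$. For every $\nu\in\Z^t$, let integers $1\le p\le y\le y'$ and a finite set $\cR_\nu(\lambda)$ of level $y'$ be given. Each element carries polynomials $f_l$, $l\in L$, of the above kind, which do not depend on $\lambda$. We require that, whenever the element belongs to $\cR_\nu(\lambda)$,
\begin{equation}\label{eq:transversal}
f_l\text{ is $y'$-small and } f_l'\text{ is not $p$-small}\qquad\text{for all } l\in L .
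\end{equation}
Let $Q$ be the set of $\lambda'$ with $\lambda'_l\in Q_y(\lambda_l)$ for $l\in L$ and $\lambda_l'=\lambda_l$ for $l\notin L$. The set
\[
\cR^*_\nu(\lambda):=\bigcup_{\lambda'\in Q}\cR_\nu(\lambda')
\]
collects the elements that are still possible at precision $y$.

\begin{lemma}\label{lem:select}
For almost every $\lambda$ the following holds. If $\nu=\nu(n)$ satisfies $|\nu|=O(n)$, and the associated integers $p,y,y'$ lie between two positive multiples of $n$, then
\[
\#\cR_\nu(\lambda)\lesssim\exp\Big(-(y'-y-p)\sum_{l\in L}\chi_l\Big)\,\#\cR_\nu^*(\lambda).
\]
\end{lemma}

\begin{proof}
We need only consider sets $Q$ contained in $\Lambda$. Let $\pi_\nu$ be the maximum, over all elements of $\cR_\nu^*$, of the relative measure of those $\lambda'\in Q$ for which the element belongs to $\cR_\nu(\lambda')$. The mean of $\#\cR_\nu$ over $Q$ is at most $\pi_\nu\#\cR^*_\nu$. By Markov's inequality and the Borel--Cantelli lemma, almost every $\lambda$ satisfies
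\[
\#\cR_\nu(\lambda)\le(1+|\nu|)^{t+1}\pi_\nu\,\#\cR^*_\nu(\lambda)
\]
for all but finitely many $\nu$. For each of the remaining $\nu$ the integer $y$ is fixed, so they do not occur for large $n$.

It remains to bound $\pi_\nu$. Take an element of $\cR^*_\nu$ and $l\in L$. As $p\le y$, the derivative $f_l'$ is not $p$-small at $\lambda$. It varies by at most $C|\lambda_l|^p$ on the convex set $Q_p(\lambda_l)$. For large $n$ we conclude
\[
|f_l(\zeta)-f_l(\zeta')|\ge|\lambda_l|^p|\zeta-\zeta'|\qquad\text{for all }\zeta,\zeta'\in Q_p(\lambda_l).
\]
On $Q_y(\lambda_l)$ we have $|\zeta|^{y'}\le2|\lambda_l|^{y'}$. Hence the points of this cube at which $f_l$ is $y'$-small form a set of diameter $\lesssim|\lambda_l|^{y'-p}$. Its relative measure is $\lesssim e^{-\chi_l(y'-p-y)}$. Multiplying over $l\in L$ finishes the proof.
\end{proof}

\begin{remark}
Each set to which we apply Lemma~\ref{lem:select} is defined by one of countably many explicit rules, in terms of a bounded number of integers of size $O(n)$. These integers are lengths, precisions and logarithms of thresholds, and they make up $\nu$. Since the lemma holds for all $\nu$ at once, we may choose them after $\lambda$ has been fixed.
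\end{remark}

\subsection{A priori estimates for $N_n(\sigma)$}

We show that prescribing one more derivative costs its full share of entropy, provided that the following derivative costs anything at all.

\begin{lemma}\label{lem:drop}
For almost every $\lambda$, and all $\sigma$ and $l$ with $\sigma_l\ge1$,
\[
\alpha(\sigma+e_l)<\alpha(\sigma)\quad\Longrightarrow\quad\alpha(\sigma)\le\alpha(\sigma-e_l)-\chi_l .
\]
\end{lemma}

\begin{proof}
We abbreviate $\alpha:=\alpha(\sigma)$ and $\alpha^\pm:=\alpha(\sigma\pm e_l)$. Suppose that $\alpha^+<\alpha$ and $\gamma:=\alpha-\alpha^-+\chi_l>0$. Choose $\eps\in(0,1/2)$, $\delta>0$ and $J\in\N$ such that
\[
\eps\chi_l\le\gamma/8,\qquad\delta<\min\{\gamma/8,\ \eps(\alpha-\alpha^+)\},\qquad J\gamma/4>h ,
\]
and put $n_j:=2^jn$, $p_j:=\lfloor\eps n_j\rfloor$ and $T_j:=\lfloor(\alpha-\delta)n_j\rfloor$.

Two words $v,w$ of length $n_j$ are called neighbors if $(P_k^{vw})^{(s)}$ is $n_j$-small for all $k$ and all $s<\sigma_k$. They are called partners if, in addition, $(P_l^{vw})^{(\sigma_l)}$ is not $p_j$-small. Starting from $\cS_0:=\D^n$, let $\cR_j$ be the set of pairs $(v,w)$ of partners of length $n_j$ such that both halves of $w$ lie in $\cS_{j-1}$. Let $\cS_j$ be the set of words $w$ that occur in at least $e^{T_j}$ of these pairs. Both sets have level $n_j$.

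\emph{Step 1: $\cS_J$ is empty for large $n$.} We apply Lemma~\ref{lem:select} to $\cR_j$ with $L=\{l\}$, $f_l=(P_l^{vw})^{(\sigma_l-1)}$, $p=p_j$, $y=n_{j-1}$ and $y'=n_j$.

Let $(v,w)\in\cR_j^*$. Since $\cS_{j-1}$ has level $y$, both halves of $w$ lie in $\cS_{j-1}(\lambda)$. The words are neighbors at some $\lambda'\in Q$, so $|f_l|\lesssim|\lambda_l|^y$ on all of $Q_y(\lambda_l)$. Integrating from $\lambda_l'$, we see that the lower derivatives of $P_l^{vw}$ are $\lesssim|\lambda_l|^{2y}=|\lambda_l|^{n_j}$ on this cube. The other coordinates of $\lambda'$ and $\lambda$ agree. For given $w$, Lemma~\ref{lem:split} therefore leaves $\lesssim e^{\alpha y}$ choices for the first half of $v$, and then $\lesssim e^{\alpha^-y}$ choices for the second half. We obtain
\[
\#\cS_j\le e^{-T_j}\#\cR_j\lesssim(\#\cS_{j-1})^2\,e^{(\alpha+\alpha^-)y-\chi_l(y-p_j)-T_j}
\lesssim(\#\cS_{j-1})^2\,e^{-\gamma n_j/4}.
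\]
By induction, $\#\cS_J\lesssim e^{(h-J\gamma/4)n_J}$, which tends to zero.

\emph{Step 2: $\cS_J$ is not empty for large $n$.} Let $F\subset\D^{n_J}$ be an extremal set for $N_{n_J}(\sigma)$. Consider a window $[i,i+n_j)$, where $1\le j\le J$ and $i$ is a multiple of $n_j$. Call a prefix of length $i$ poor if the words of $F$ with this prefix have fewer than $e^{(\alpha-\delta/2)n_j}$ different subwords in the window. Counting prefixes, windows and remainders by Lemma~\ref{lem:split}, we see that $\lesssim e^{\alpha n_J-\delta n_j/2}$ words of $F$ have a poor prefix. The number of windows is bounded and $\#F=e^{\alpha n_J+o(n)}$. Hence some $w\in F$ has no poor prefix.

By Lemma~\ref{lem:split} and \eqref{eq:small}, the subword of $w$ in each window has at least $e^{(\alpha-\delta/2)n_j}$ neighbors. For a neighbor that is not a partner, there are $\lesssim e^{\alpha^+p_j}$ choices for the first $p_j$ letters and $\lesssim e^{\alpha(n_j-p_j)}$ choices for the rest. By the choice of $\delta$, these neighbors are negligible, and at least $e^{T_j}$ partners remain. Induction on $j$ shows that the subword in each window of length $n_j$ lies in $\cS_j$. Thus $w\in\cS_J$, contradicting Step 1.
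\end{proof}

\begin{theorem}\label{thm:apriori}
For almost every $\lambda\in\Lambda$ and every $\sigma\in\N_0^r$,
\[
\alpha(\sigma)\le\max\Big\{0,\ h-\sum_{l=1}^r\sigma_l\chi_l\Big\}.
\]
\end{theorem}

\begin{proof}
Let $\alpha(\sigma)>0$ and $\sigma_l\ge1$. By Lemma~\ref{lem:alpha} there is a largest $k\ge0$ with $\alpha(\sigma+ke_l)=\alpha(\sigma)$. Lemma~\ref{lem:drop} applies to $\sigma+ke_l$ and gives $\alpha(\sigma+(k-1)e_l)\ge\alpha(\sigma)+\chi_l$. By monotonicity this forces $k=0$, so $\alpha(\sigma)\le\alpha(\sigma-e_l)-\chi_l$. The claim follows by induction from $\alpha(0)=h$.
\end{proof}

In the rest of the paper we only consider $\lambda$ with $\chi<h$, and we set
\[
\beta:=h-\chi>0,\qquad c:=\min\{\beta,\chi_1,\dots,\chi_r\}>0 .
\]
Theorem~\ref{thm:apriori} shows that, almost everywhere,
\begin{equation}\label{eq:apriori}
N_n(\one)\lesssim e^{\beta n},\qquad N_n(\one+e_l)\lesssim e^{(\beta-c)n}\quad\text{for all } l .
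\end{equation}

\subsection{Auxiliary estimates}

The points $X(w)$, $w\in\D^a$, also have to be counted at scales finer than $M^a$. We call $F\subset\D^a$ a \emph{$b$-cluster} if
\[
|P_l^{vw}(\lambda_l)|\le|\lambda_l|^{a+b}\qquad\text{for all } v,w\in F\text{ and all } l .
\]
Evenly spread points would give clusters of size about $e^{\beta a-\chi b}$. Accordingly, the \emph{excess} of the $b$-cluster $F$ is defined as $\log\#F-\beta a+\chi b$, and $E(a,b)$ denotes the largest possible excess.

The suffixes of those words of a $b$-cluster that have a given prefix form a $b$-cluster. Together with \eqref{eq:apriori} and Lemma~\ref{lem:split}, this yields
\begin{equation}\label{eq:E}
E(a,b)\le\chi b+o(n),\qquad E(a+a',b)\le E(a,b)+o(n).
\end{equation}
For $v\in\D^\ell$, let $F_v$ be the set of words $w$ whose concatenation $wv$ lies in $F$. If $F$ is a $b$-cluster, then $F_v$ is an $(\ell+b)$-cluster, and in particular an $\ell$-cluster.

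Two words $v,w$ of length $i$ are called \emph{$b$-close} if every $P_l^{vw}$ is $(i+b)$-small. They are called \emph{$p$-transversal} if no derivative $(P_l^{vw})'$ is $p$-small.

The next lemma shows that excess propagates. If a cluster gains excess at rate $\theta$ between the precisions $g$ and $b$, then its long suffixes are rare, and many of its words must share the same suffix. In the statement, $\cS(\lambda)$ is taken from a family, fixed in advance, that is indexed by a bounded number of integers of size $O(n)$.

\begin{lemma}\label{lem:chain}
For almost every $\lambda$ the following holds. Let $a\ge\ell\ge y_0\ge b>g\ge0$ be fixed integer multiples of $n$, and let $\cS\subset\D^\ell$ have level $y_0$. Let $x_0\ge0$ and $\theta>0$, and assume:
\begin{enumerate}
\item[(i)] If $y_0\le i\le\ell$, and the suffixes of length $i$ of some words in $\cS$ with a common prefix of length $\ell-i$ form a $g$-cluster, then its excess is at most $x_0+o(n)$.
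\item[(ii)] The set $F\subset\D^a$ is a $b$-cluster of excess at least $x_0+\theta(b-g)-o(n)$, and its suffixes of length $\ell$ lie in $\cS$.
\end{enumerate}
Then, for $0<\eps<\min\{\theta,\chi\}$ and large $n$, there is $v\in\D^\ell$ such that the $\ell$-cluster $F_v$ has excess at least
\[
\log\frac{q^\ell}{\#\cS}+(\theta-\eps)(\ell-y_0)-C_*b .
\]
The constant $C_*$ depends only on $\lambda$, $\eps$ and an upper bound for $b/(b-g)$.
\end{lemma}

\begin{proof}
Put $m:=b-g$ and $p:=\lfloor\eps m/\chi\rfloor$. Let $i_j:=y_0+jm$ for $0\le j<J$, where $J:=\lfloor(\ell-y_0)/m\rfloor+1$.

\emph{Step 1: regularization.} We use the standard uniformization of a tree, compare \cite{Sh19}. Run through the numbers $i\in\{i_j-p,\,i_j:0\le j<J\}$ in increasing order. At each stage, group the words by their prefix of length $a-i$. Keep only the groups whose size lies in one dyadic range $[R_i,2R_i)$, chosen so that the most words survive. Each stage loses a factor $O(n)$ and removes the groups of earlier stages only as a whole. We arrive at a subset $F'$ with $\#F\lesssim\#F'$ in which all groups have the prescribed sizes.

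Set $x(i):=\log R_i-\beta i+\chi b$. Lemma~\ref{lem:split} and \eqref{eq:apriori} give
\[
R_i\lesssim e^{\beta i},\qquad R_i\lesssim e^{\beta(i-i')}R_{i'}\quad(i'<i),\qquad\#F'\lesssim e^{\beta(a-i)}R_i .
\]
Thus, up to errors $o(n)$, the function $x$ is nonincreasing and
\begin{equation}\label{eq:x}
x_0+\theta m\le x(i)\le\chi b .
\end{equation}
We call $j$ good if $x(i_j-p)-x(i_j)\le cp/2$. The intervals $(i_j-p,i_j)$ are disjoint. Hence at most $J_0$ indices are not good, where $J_0$ depends only on $\lambda$, $\eps$ and the bound for $b/m$.

Let $j$ be good, $i=i_j$ and $w\in F'$. At least $R_i$ words of $F'$ share the first $a-i$ letters with $w$, and their suffixes of length $i$ are $b$-close to that of $w$. If such a suffix is not $p$-transversal to that of $w$, then \eqref{eq:apriori} leaves $\lesssim e^{(\beta-c)p}$ choices for its first $p$ letters. The number of these suffixes is therefore
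\[
\lesssim e^{(\beta-c)p}R_{i-p}\le e^{-cp/2}R_i .
\]
For large $n$, at least $e^{T_j}$ transversal suffixes remain, where $T_j:=\lfloor\log(R_{i_j}/2)\rfloor$.

\emph{Step 2: refinement.} Put $\cS_{-1}:=\cS$, and $\cS_j:=\cS_{j-1}$ if $j$ is not good. If $j$ is good, let $\cR_j$ consist of the pairs $(v,w)\in\cS\times\cS_{j-1}$ that share their first $\ell-i_j$ letters and whose suffixes of length $i_j$ are $b$-close and $p$-transversal. Let $\cS_j$ be the set of $w$ that occur in at least $e^{T_j}$ such pairs. By Step 1, every $\cS_j$ contains the suffixes of length $\ell$ of all words in $F'$.

The set $\cS_j$ has level $i_j+b=i_{j+1}+g$. We apply Lemma~\ref{lem:select} to $\cR_j$ with $L=\{1,\dots,r\}$, $y=i_j+g$, $y'=i_j+b$, and the polynomials of the two suffixes. Both $\cS$ and $\cS_{j-1}$ have level $y$. For a pair in $\cR_j^*$, the polynomials are $\lesssim|\lambda_l|^y$ at $\lambda$. So for fixed $w$, the possible suffixes of $v$ are covered by $e^{o(n)}$ $g$-clusters, and (i) gives
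\[
\#\cR_j^*\lesssim e^{\beta i_j-\chi g+x_0}\,\#\cS_{j-1}.
\]
Using \eqref{eq:x}, we obtain for every good $j$
\[
\#\cS_j\lesssim e^{-T_j-\chi(m-p)+\beta i_j-\chi g+x_0}\,\#\cS_{j-1}\lesssim e^{-(\theta-\eps)m}\,\#\cS_{j-1}.
\]

\emph{Step 3: a common suffix.} Some $v$ satisfies $\#F_v\ge\#F'/\#\cS_{J-1}$. Since $\log\#F\ge\beta a-\chi b-o(n)$ and $\beta+\chi=h$, the $\ell$-cluster $F_v\subset\D^{a-\ell}$ has excess at least
\[
h\ell-\log\#\cS+(\theta-\eps)m(J-J_0)-\chi b-o(n).
\]
Finally, $mJ\ge\ell-y_0$, and $\theta m\le\chi b$ by \eqref{eq:x}. The claim follows with $C_*:=(J_0+2)\chi$.
\end{proof}

\section{Convergence of the density iteration}\label{sec4}

We now estimate the increments
\[
u_n:=f_{n+1}-f_n=\cL^n\psi,\qquad\psi:=f_1-f_0 ,
\]
of Algorithm A. Note that $\psi\in C_c^\infty(\R^d)$ has integral zero.

\subsection{Convergence in $L^2$}

Let $\rho_n$ be the distribution of $M^{-n}X(w)$ for uniform $w\in\D^n$. Then $u_n(M^nx)=e^{\chi n}(\rho_n*\psi)(x)$. The integration by parts in the following proof is in the spirit of \cite{PeSc00}.

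\begin{theorem}\label{thm:L2}
For almost every $\lambda$ with $\chi<h$ there are $\tau,C>0$ such that
\[
e^{\chi n}\,\|\rho_n*\psi\|_{H^d(\R^d)}^2\le Ce^{-2\tau n}\qquad\text{for all } n .
\]
In particular, $\|u_n\|_{L^2}\le Ce^{-\tau n}$.
\end{theorem}

\begin{proof}
Fix $\Phi\in C_c^3(\R^d)$ with $\widehat\Phi(\xi)\ge(1+|\xi|)^{-C}$. A suitable multiple of a Bessel kernel of high order times a smooth, compactly supported, positive definite function will do. With $Y^{vw}:=M^{-n}(X(v)-X(w))$ we define
\[
I_n(\lambda):=-e^{\chi n}q^{-2n}\sum_{v,w\in\D^n}\Delta\Phi(Y^{vw})
=\frac{e^{\chi n}}{(2\pi)^d}\int|\widehat\rho_n(\xi)|^2|\xi|^2\widehat\Phi(\xi)\,d\xi\ge0 .
\]
As $\widehat\psi$ is a Schwartz function with $\widehat\psi(0)=0$, the left-hand side of the claim is at most $CI_n$. Let $\lambda^0$ satisfy \eqref{eq:apriori}. By the Borel--Cantelli lemma and a countable covering, it suffices to show that the integral of $I_n$ over some neighborhood of $\lambda^0$ decays exponentially.

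In the rest of the proof, $\beta$ and $c$ are evaluated at $\lambda^0$. Choose $0<\varrho_-<|\lambda_l^0|<\varrho_+<1$ for all $l$, and $\eps>0$ with $\varrho_+e^{4\eps}<1$. Put $\eps':=\eps/\log(1/\varrho_-)$ and $\delta:=\min\{\eps/2,\,c\eps'/4\}$. By Lemma~\ref{lem:alpha} there is a neighborhood $U$ of $\lambda^0$ on which $\varrho_-<|\lambda_l|<\varrho_+$, $\chi\le h-\beta+\delta$, and
\[
N_n(\one)\le Ce^{(\beta+\delta)n},\qquad N_n(\one+e_l)\le Ce^{(\beta-c+\delta)n}.
\]
In particular, we have on $U$
\begin{equation}\label{eq:pairs}
e^{\chi n}q^{-2n}\,\#\{(v,w):Y^{vw}\in\operatorname{supp}\Phi\}\le Ce^{2\delta n}.
\end{equation}
Let $\omega\in C_c^\infty(U)$ be nonnegative and equal to one near $\lambda^0$. Let $\vartheta:\mathbb C\to[0,1]$ be smooth, zero for $|\zeta|\le1$ and one for $|\zeta|\ge2$. We split each term of $I_n$ by the cutoff
\[
\vartheta^{vw}(\lambda):=\prod_{l=1}^r\vartheta\big(e^{\eps n}(P_l^{vw})'(\lambda_l)\big).
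\]
If $\vartheta^{vw}\neq1$, then $|(P_l^{vw})'(\lambda_l)|\le2|\lambda_l|^p$ for some $l$, where $p:=\lfloor\eps'n\rfloor$. We count the first $p$ letters of $v$ by $N_p(\one+e_l)$ and the others by $N_{n-p}(\one)$. The part of $I_n$ carrying the factors $1-\vartheta^{vw}$ is then bounded by $Cn^Ce^{2\delta n-cp}$, which decays exponentially.

For the other part, fix $v,w$ and write $P:=P_l^{vw}$ and $Y:=Y^{vw}$. The coordinate $Y_l=\lambda_l^{-n}P(\lambda_l)$ depends only on $\lambda_l$, and holomorphically so if $\F_l=\mathbb C$. Its derivative is
\[
Y_l'=\lambda_l^{-n}\big(P'(\lambda_l)-nP(\lambda_l)/\lambda_l\big).
\]
On the relevant support we have $|P(\lambda_l)|\le C\varrho_+^n$ and $|P'(\lambda_l)|\ge e^{-\eps n}$. For large $n$ this gives
\[
|1/Y_l'|\le2\varrho_+^ne^{\eps n},\qquad|(1/Y_l')'|\le Cn\varrho_+^ne^{2\eps n}.
\]
By the chain rule, $\Delta\Phi(Y)$ is a linear combination of first $\lambda$-derivatives of the components of $\nabla\Phi(Y(\lambda))$. Up to sign, the coefficients are the real and imaginary parts of the $1/Y_l'$. One integration by parts yields
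\[
\Big|\int\omega\,\vartheta^{vw}e^{\chi n}\Delta\Phi(Y)\,d\lambda\Big|\le Cn\varrho_+^ne^{2\eps n}\int_Ue^{\chi n}\,1_{\operatorname{supp}\Phi}(Y)\,d\lambda .
\]
Summing over $v,w$ and using \eqref{eq:pairs}, we bound this part of $\int\omega I_n\,d\lambda$ by $Cn\varrho_+^ne^{(2\eps+2\delta)n}\le Cne^{-\eps n}$.
\end{proof}

\subsection{Estimates below the natural scale}

The passage from $L^2$ to $L^\infty$ rests on the fact that $b$-clusters have little excess once the words are much longer than $b$. For $K\in\N$ we define
\[
\Gamma(K):=\limsup_{n\to\infty}\frac{E(Kn,n)}n .
\]
By \eqref{eq:E}, this sequence is nonincreasing and bounded above by $\chi$.

\begin{theorem}\label{thm:excess}
For almost every $\lambda$ with $\chi<h$ we have $\lim_{K\to\infty}\Gamma(K)\le0$.
\end{theorem}

\begin{proof}
Suppose that $\gamma:=\lim_K\Gamma(K)>0$. We will produce clusters whose excess exceeds the rate $\gamma$ by a fixed amount.

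\emph{Step 1: choice of constants.} Put $\kappa:=c\gamma/(8\chi)\le\gamma/8$, and choose an integer $H\ge2$ with $\Gamma(H-1)<\gamma+\kappa$. Set
\[
B:=8H+2,\qquad\eta:=\frac\kappa{4BH},\qquad\eps:=\frac\eta2 .
\]
Let $C_*$ be the constant of Lemma~\ref{lem:chain} for this $\eps$ and $b/(b-g)\le2$. Next, choose integer multiples $z$ and $\ell'\ge BHz$ of $n$, in this order, so large that
\begin{gather}
(C_*+\chi)n\le\kappa z/8,\label{eq:z}\\
(\gamma+2\eta)(\ell'-BHz)-C_*BHz\ge(\gamma+\eta)\ell' .\label{eq:ell}
\end{gather}
Finally, choose $K$ with $\Gamma(K)<\gamma+\eta$, and put $a:=(K+2)\ell'$. Since $\Gamma(a/n)\ge\gamma$, along a subsequence there are $n$-clusters $F\subset\D^a$ of excess at least $\gamma n-o(n)$.

\emph{Step 2: crowded blocks.} Let $p:=\lfloor\gamma z/(4\chi)\rfloor$ and $T:=\lfloor\beta Hz-\chi z+\gamma z/2\rfloor$. Define $\cA$ as the set of words of length $Hz$ that are $z$-close and $p$-transversal to at least $e^T$ words. This set has level $(H+1)z$.

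We apply Lemma~\ref{lem:select} to the set of all $z$-close and $p$-transversal pairs, with $y=Hz$ and $y'=(H+1)z$. By \eqref{eq:apriori}, $\#\cR^*\lesssim q^{Hz}e^{\beta Hz}$. Hence
\begin{equation}\label{eq:A}
\#\cA\lesssim q^{Hz}e^{\beta Hz-\chi(z-p)-T}\lesssim q^{Hz}e^{-\gamma z/4}.
\end{equation}
Now fix any word of length $Hz$, and count the words that are $z$-close but not $p$-transversal to it. There are $\lesssim e^{(\beta-c)p}$ choices for the first $p$ letters. For each of them, the remaining letters are covered by $e^{o(n)}$ $z$-clusters of length $Hz-p\ge(H-1)z$. By \eqref{eq:E}, these clusters have excess at most $(\gamma+\kappa)z+o(n)$. Since $cp=2\kappa z+O(1)$, the count is $\lesssim e^{\beta Hz-\chi z+(\gamma-\kappa)z}$. Adding the transversal words, we conclude:
\begin{equation}\label{eq:notA}
\begin{gathered}
\text{a $z$-cluster in $\D^{Hz}$ that contains a word outside $\cA$}\\
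\text{has excess at most $(\gamma-\kappa)z+o(n)$.}
\end{gathered}
\end{equation}

For $1\le k\le B-1$, the $k$-th block of a word is the subword of length $Hz$ that is followed by exactly $kHz$ letters. After passing to a subset of $F$ of proportion at least $1/B$ and to a subsequence, we are in one of two cases. Either all $B-1$ blocks of all words of $F$ lie in $\cA$, or there is one $k$ such that the $k$-th block of every word of $F$ lies outside $\cA$.

\emph{Step 3: all blocks lie in $\cA$.} Let $\ell:=BHz$, and let $\cS\subset\D^\ell$ be the set of words whose $B-1$ blocks lie in $\cA$. By \eqref{eq:A},
\[
\log(q^\ell/\#\cS)\ge(B-1)\gamma z/4-o(n)=2\gamma Hz+\gamma z/4-o(n).
\]
We apply Lemma~\ref{lem:chain} with $y_0=2Hz$, $b=n$, $g=0$, $x_0=0$ and $\theta=\gamma$. Condition (i) follows from \eqref{eq:E}. Using $\eps\ell=\kappa z/8$ and \eqref{eq:z}, we obtain an $\ell$-cluster of length $a-\ell$ with excess at least
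\[
2\gamma Hz+\frac{\gamma z}4+(\gamma-\eps)(\ell-2Hz)-(C_*+\chi)n
\ \ge\ \gamma\ell+\frac{(\gamma-\kappa)z}4\ \ge\ (\gamma+\eta)\ell .
\]

\emph{Step 4: the $k$-th block lies outside $\cA$.} Let $\ell:=kHz\ge2z$. We first apply Lemma~\ref{lem:chain} with $\cS=\D^\ell$, $y_0=b=n$, $g=0$, $x_0=0$ and $\theta=\gamma$. This gives an $\ell$-cluster $F_v$ of length $a-\ell$, all of whose words end with a block outside $\cA$. By \eqref{eq:z} and $\eta\ell\le\kappa z/4$, its excess is at least
\[
(\gamma-\eps)(\ell-n)-C_*n\ \ge\ \gamma\ell-\frac{\kappa z}4\ \ge\ (\gamma-\kappa)z+(\gamma+3\eta)(\ell-z).
\]
We apply the lemma a second time, now to $F_v$ and to the set $\cS$ of all words of length $\ell'$ whose last $Hz$ letters lie outside $\cA$. The parameters are
\[
y_0=BHz,\qquad b=\ell,\qquad g=z,\qquad x_0=(\gamma-\kappa)z,\qquad\theta=\gamma+3\eta .
\]
Condition (ii) has just been checked. For (i), we count the first $i-Hz$ letters of a suffix by \eqref{eq:apriori} and the last $Hz$ letters by \eqref{eq:notA}. In view of \eqref{eq:ell}, the lemma yields an $\ell'$-cluster of length $a-\ell-\ell'$ with excess at least $(\gamma+\eta)\ell'$.

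\emph{Step 5: contradiction.} In both cases we have found, for a fixed multiple $b\le\ell'$ of $n$ and infinitely many $n$, a $b$-cluster of length at least $Kb$ and excess at least $(\gamma+\eta)b$. By \eqref{eq:E} this implies $\Gamma(K)\ge\gamma+\eta$, contrary to the choice of $K$.
\end{proof}

\subsection{Uniform convergence and interior points}\label{sec43}

The two estimates can now be combined.

\begin{theorem}\label{thm:uniform}
Let Assumption SD hold. For almost every $\lambda\in\Lambda$ with $q\,|\det M_\lambda|>1$, the iterates of Algorithm A converge uniformly at a geometric rate. Their limit is a H\"older continuous density of $\mu$.
\end{theorem}

\begin{proof}
For $k\in\Z^d$, let $s_k$ be the supremum of $|u_n|$ on the cell $M^n(k+[0,1)^d)$. The support of $u_n$ lies in a fixed ball, which meets at most $Ce^{\chi n}$ cells. The Cauchy--Schwarz inequality, the Sobolev embedding on unit cubes, and Theorem~\ref{thm:L2} give
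\[
\sum_ks_k\le Ce^{\chi n/2}\,e^{\chi n}\,\|\rho_n*\psi\|_{H^d}\le Ce^{\chi n-\tau n}.
\]
Since $u_{a+n}=\cL^au_n$, we have
\[
u_{a+n}(x)=e^{-\beta a}\sum_{w\in\D^a}u_n\big(M^{-a}(x-X(w))\big).
\]
The words for which the argument lies in a given cell split into a bounded number of $n$-clusters. Their number is therefore at most $Ce^{\beta a-\chi n+E(a,n)}$, and
\[
\|u_{a+n}\|_\infty\le Ce^{E(a,n)-\tau n}.
\]
By Theorem~\ref{thm:excess} there is $K$ with $\Gamma(K)<\tau/2$. Taking $Kn\le a\le Kn+K$ and using \eqref{eq:E}, we get
\[
\|u_j\|_\infty\le Ce^{-\tau'j}\quad\text{for all } j,\qquad\tau':=\frac{\tau}{2(K+1)} .
\]
Hence $f_j$ converges uniformly and geometrically, and its limit is a density of $\mu$.

The definition of $\cL$ also gives $\|\nabla u_j\|_\infty\le Ce^{\tau''j}$ for some $\tau''>0$. By interpolation, $\sum_ju_j$ converges in every H\"older norm of exponent less than $\tau'/(\tau'+\tau'')$.
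\end{proof}

We arrive at the main result, which no longer involves Assumption SD.

\begin{theorem}\label{thm:main}
Let $d\ge1$, and let $\D\subset\R^d$ be any set with $q\ge2$ elements. For Lebesgue almost every real $d\times d$ matrix $M$ with spectral radius less than one and
\[
q\,|\det M|>1,
\]
the measure $\mu$ has a H\"older continuous density, and $\K$ is the closure of its interior.
\end{theorem}

\begin{proof}
The measure $\mu$ depends weakly continuously on $M$. By the Arzel\`a--Ascoli theorem, the matrices for which it has a H\"older continuous density form a countable union of closed sets. Thus the exceptional set is Borel, and it is null by Theorem~\ref{thm:uniform} and Lemma~\ref{lem:reduction}. If $f$ is the density, then $\K=\operatorname{supp}\mu$ is the closure of the open set $\{f>0\}$.
\end{proof}

By Lemma~\ref{lem:necessary}, the bound on the determinant cannot be lowered. Diagonal matrices form a null set for $d\ge2$, but Theorem~\ref{thm:uniform} applies to them directly, with $\D=\{\pm(1,\dots,1)\}$. This gives the sharp range for the simultaneous expansions studied in \cite{Sh06,Gu08,DJK14,HS17}, up to a null set.

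\begin{corollary}
For almost every $(\lambda_1,\dots,\lambda_d)\in(0,1)^d$ with $\lambda_1\cdots\lambda_d>1/2$, the set
\[
\Big\{\sum_{j=0}^\infty\epsilon_j\,(\lambda_1^j,\dots,\lambda_d^j):\ \epsilon_j\in\{-1,1\}\Big\}
\]
has interior points, and the corresponding Bernoulli convolution in $\R^d$ has a H\"older continuous density.
\end{corollary}

Finally, we return to the control system from the introduction. The data rate theorem \cite{NE04} identifies $\log|\det A|$ as the critical information rate for an expanding matrix $A$ when the controller may choose its control values. For typical $A$, the same rate suffices for boundedness with prescribed control values.

\begin{corollary}
Let $\D\subset\R^d$ have $q\ge2$ elements. For almost every matrix $A$ with all eigenvalues outside the closed unit disc and $|\det A|<q$, there is a nonempty, bounded, open set $\Omega$ with the following property: for each $x\in\Omega$ there is $a\in\D$ with $A(x-a)\in\Omega$. If $|\det A|>q$, no such set exists.
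\end{corollary}

\begin{proof}
Put $M:=A^{-1}$; inversion preserves null sets. Let $f$ be the density from Theorem~\ref{thm:main}, and set $\Omega:=\{f>0\}$. For $x\in\Omega$, the identity $f=\cL f$ shows that $f(A(x-a))>0$ for some $a\in\D$. Conversely, every bounded set with the stated property is contained in $\K$, so the last claim follows from Lemma~\ref{lem:necessary}.
\end{proof}

\begin{remark}
The proof does not decide the question for an individual matrix, and it gives no explicit H\"older exponent. Some exceptions are unavoidable: for $d\ge2$, two digits and $M$ a multiple of the identity, $\K$ lies on a line. Systems with several different linear parts are not covered.
\end{remark}

\end{document}
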